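\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\tors}{{\mathrm{tors}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Uniform boundedness of torsion over cyclotomic $\Z_\ell$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

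\begin{document}

\begin{abstract}
We prove that the torsion subgroup of an elliptic curve defined over the cyclotomic $\Z_\ell$-extension of a number field $K$ has order bounded in terms of $\ell$ and $[K:\Q]$ alone, extending Merel's 1996 theorem from number fields to these infinite extensions.
The same holds over $K(\mu_{\ell^\infty})$.
The proof moves a point of $X_1(p)$ down the tower one layer at a time.
For high layers, we show that almost no newform of level $p$ has a vanishing twisted central $L$-value.
For low layers, we show that certain modular symbols are linearly independent modulo $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $\ell$.
Let $\Q_\infty$ be the $\Z_\ell$-extension of $\Q$, and let $L_n$ be its \defi{$n$th layer}, the subfield of degree $\ell^n$.
The finite extensions $F$ of $\Q_\infty$ are the cyclotomic $\Z_\ell$-extensions of number fields.
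For each elliptic curve $E$ over such a field, $E(F)_\tors$ is finite \cite{Ima,Rib}.
We will bound its order independently of $E$; see Theorem~\ref{T:main}.
(Over number fields, the corresponding statement is Merel's theorem \cite{Mer}, which builds on work of Mazur and Kamienny \cite{Maz,Kam,KM}. See \cite{Par} for explicit bounds and \cite{Yap} for a new proof.)

For curves \emph{defined over $\Q$}, the possible torsion groups over $\Q_\infty$, $\Q(\mu_{\ell^\infty})$ and $\Q^{\mathrm{ab}}$ are studied in \cite{CDKN}, \cite{GV} and \cite{Cho}, and those over $\Z_\ell$-extensions of quadratic fields in \cite{Avc,Li,XY}.
For curves defined over $\Q_\infty$ itself, one can treat one modular curve at a time, using the theorems of Kato and Rohrlich \cite{Kat,Roh} or, as in \cite{Tho}, Iwasawa theory.
To our knowledge, no bound on the primes dividing the torsion of such curves was known, even for $F=\Q_\infty$.
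Bounding these primes is the bulk of our work.

A point of order $p$ on $E$ gives a divisor of degree at most $d=[F:\Q_\infty]$ on $X_1(p)$ over some layer $L_n$, and we have no control over $n$.
Merel's argument, applied to its trace to $\Q$, would need $d\ell^n$ Hecke operators to be linearly independent, which is impossible for large $n$.
Instead we compare the divisor with one of its conjugates over $L_{n-1}$, so that only $d$ Hecke operators are involved.
Kato's theorem then shows that the divisor descends to $L_{n-1}$, provided that enough twisted $L$-values at layer $n$ are nonzero.

The difficulty is to prove this for \emph{every} $n$ once $p$ is large.
Rohrlich's method of averaging over Galois conjugate characters \cite{Roh} (see also \cite{LR,Chi,BBMM}) needs the conductor of $L_n$ to exceed the degree of the Hecke field, which may be of size $p$.
The intersection arguments of Merel and Parent \cite{Mer,Par}, on the other hand, concern Hecke operators of index much smaller than $p$.
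We extend both methods until they meet, at conductor $p^{3/2}$.

\section{Modular curves}

Let $p\ge5$ be a prime different from $\ell$.
Let $X_0=X_0(p)$, and let $X_1$ be the model of $X_1(p)$ that classifies elliptic curves with an embedding of $\mu_p$.
Both are smooth and proper over $\Z[1/p]$.
On each, the cusp $\infty$ is a section, the Tate parameter $q$ is a formal coordinate along it, and the map $X_1\to X_0$ preserves $q$; see \cite{DI}.
The diamond operators $\dia\alpha$, for $\alpha\in\F_p^\times/\{\pm1\}$, give disjoint sections $\dia\alpha\infty$ of $X_1$.
On $X_0$ we allow only $\alpha=1$.

Let $X$ be $X_0$ or $X_1$, and fix an embedding $\Qbar\subset\Qbar_\ell$.
A point of $X(\Qbar)$ is \defi{near infinity} if it has the same reduction as some $\dia\alpha\infty$.
The coordinate $q\circ\dia\alpha^{-1}$ identifies the residue disc of $\dia\alpha\infty$ with the open unit disc.

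Let $J$ be the Jacobian of $X$.
Let $\T\subset\operatorname{End}J$ be the ring generated by the $T_m$ and $\dia\alpha$, normalized to act in the usual way on the $1$-forms $f\,dq/q$, where $f=\sum a_m(f)q^m$ is a cusp form of weight $2$.
The pairing $(t,f)\mapsto a_1(tf)$ identifies $\T\otimes\Q$ with the Lie algebra of $J$.
There are no oldforms, so $\T\otimes\Q$ is a product of fields, and its homomorphisms to $\C$ correspond to the newforms.
For cusps $x,x'$, let $\{x,x'\}\in H_1(X(\C),\mathrm{cusps};\Z)$ be the class of the geodesic from $x$ to $x'$, as in \cite{Man}.

For $n\ge1$, let $N_n$ be the conductor of $L_n$; it is $\ell^{n+1}$ for odd $\ell$, and $2^{n+2}$ for $\ell=2$.
Let $\sigma_a\in G_n=\Gal(L_n/\Q)$ be the image of $a\in(\Z/N_n\Z)^\times$.
A faithful character $\chi$ of $G_n$ is an even primitive Dirichlet character modulo $N_n$.
With $\tau$ denoting the Gauss sum, Birch's formula reads
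\begin{equation}\label{E:birch}
 \sum_{a\in(\Z/N_n\Z)^\times}\bar\chi(a)\,2\pi i\int_{i\infty}^{a/N_n}f(z)\,dz=\tau(\bar\chi)\,L(f\otimes\chi,1).
\end{equation}

\section{Main theorem}

\begin{theorem}\label{T:main}
For every prime $\ell$ and every $d\ge1$, there are constants $p(\ell,d)$ and $C(\ell,d)$ with the following property.
Let $F$ be an extension of $\Q_\infty$ of degree at most $d$, and let $E$ be an elliptic curve over $F$.
Then
\begin{itemize}
\item[(a)] every prime dividing $\#E(F)_\tors$ is at most $p(\ell,d)$;
\item[(b)] $\#E(F)_\tors\le C(\ell,d)$.
\end{itemize}
\end{theorem}

\begin{corollary}
Let $K$ be a number field.
Every elliptic curve over $K(\mu_{\ell^\infty})$ has at most $C(\ell,\ell[K:\Q])$ torsion points over that field.
\end{corollary}

\begin{proof}
The degree of $K(\mu_{\ell^\infty})$ over $\Q_\infty$ is at most $\ell[K:\Q]$.
\end{proof}

\begin{remark}
The constant $p(\ell,d)$ is effectively computable.
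Our $C(\ell,d)$ is not, because passing from primes to prime powers uses Faltings's theorem on subvarieties of abelian varieties.
We do not know whether the constants can be made independent of $\ell$.
\end{remark}

\begin{remark}
The theorem fails for general $\Z_\ell$-extensions of number fields.
If $E$ has complex multiplication and $\ell=\mathfrak l\bar{\mathfrak l}$ splits in its endomorphism ring, then all of $E[\mathfrak l^\infty]$ is defined over such an extension.
\end{remark}

\section{Arithmetic lemmas}

The first lemma is the usual starting point of Mazur's method \cite{Maz}.

\begin{lemma}\label{L:cusp}
Let $[F:\Q_\infty]\le d$, and let $p>(1+\ell^{d/2})^2$ be prime.
An elliptic curve $E$ over $F$ with a point $R\in E(F)$ of order $p$ gives a noncuspidal point $P\in X_1(F)$ all of whose conjugates over $\Q$ are near infinity.
\end{lemma}

\begin{proof}
The Weil pairing identifies $E[p]/\dia R$ with $\mu_p$.
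Let $P$ be $E/\dia R$ with this embedding of $\mu_p$.
(This rule is an isomorphism from the usual $Y_1(p)$ to the noncuspidal part of $X_1$.)
Since $\ell$ is totally ramified in $\Q_\infty$, each place of $F$ above $\ell$ has a residue field with at most $\ell^d$ elements.
Work over the corresponding completion of a number field in $F$ over which $(E,R)$ is defined.
The identity component of the special fiber of the N\'eron model has fewer than $p$ points, so $R$ has order $p$ in the component group.
As $p\ge5$, it follows that $E$ is a Tate curve and $R\notin\mu_p$.
So $P$ is a Tate curve with a multiple of its standard embedding of $\mu_p$, and it reduces to some $\dia\alpha\infty$.
\end{proof}

For the rest of this section, fix $n\ge1$, and write $L=L_n$, $G=G_n$ and $N=N_n=\ell^k$.
Let $\OO$ be the completion of the ring of integers of $L$ at the prime above $\ell$, with maximal ideal $\lambda$ and fraction field $L_\lambda$.
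The $\ell$-group $G$ acts trivially on each $\lambda^j/\lambda^{j+1}\simeq\F_\ell$.
Let $\sigma=\sigma_{1+N/\ell}$, a generator of $\Gal(L/L_{n-1})$.

The algebra $A=\T\otimes\Q[G]$ is a product of fields.
Its homomorphisms to $\C$ are the pairs $(f,\chi)$ consisting of a newform and a character of $G$.
The \defi{support} of an element $y$ of an $A$-module is the set of pairs at which $y$ has a nonzero component after tensoring with $\C$.
It has $\dim_\Q Ay$ elements.

\begin{lemma}[Kato]\label{L:kato}
There is a sign $\kappa=\pm1$ such that $L(f\otimes\chi^\kappa,1)=0$ whenever $(f,\chi)$ is in the support of an element of $J(L)\otimes\Q$.
\end{lemma}

\begin{proof}
The pair $(f,\chi)$ selects a field factor of $A$, and hence an isogeny factor of the Weil restriction $\operatorname{Res}_{L/\Q}J$.
By hypothesis, this factor has infinitely many rational points.
By the Eichler--Shimura relation and the isogeny theorem \cite{Fal}, it is isogenous to a power of the abelian variety $A_g$ attached to the newform $g=f\otimes\chi^\kappa$.
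Here $\kappa$ depends only on conventions, and its value will not matter.
If $L(g,1)\ne0$, then $L(A_g,1)\ne0$ by \cite{Shi}, and then $A_g(\Q)$ is finite by \cite[Corollary~14.3]{Kat}.
\end{proof}

In the next three lemmas, $D$ is an effective divisor on $X$ of degree at most $d$, supported on points near infinity, and \emph{defined over $L$ but not over $L_{n-1}$}.
Let $y=[\sigma D-D]\in J(L)$, and let $Y\in\T\otimes L_\lambda$ be its image under the $\ell$-adic logarithm of $J$, which is $\T[G]$-linear.
Since $1+\sigma+\dots+\sigma^{\ell-1}$ kills $y$, every $\chi$ occurring in the support of $y$ is faithful.

The following is a version of Kamienny's calculation \cite{Kam}.

\begin{lemma}\label{L:leading}
There is an integer $j$ such that $Y\in\T\otimes\lambda^j$ and the image of $Y$ in $\T\otimes\lambda^j/\lambda^{j+1}\simeq\T/\ell\T$ has the form
\[
 u=\sum_\alpha\sum_{i=1}^d c_{\alpha,i}\dia\alpha T_i,
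\]
where at least one and at most $d$ of the coefficients $c_{\alpha,i}\in\F_\ell$ are nonzero.
\end{lemma}

\begin{proof}
Normalize the valuation by $v(\ell)=1$.
We claim that
\begin{equation}\label{E:close}
 v(\sigma x-x)>1/(\ell-1)\qquad\text{for all }x\in\lambda.
\end{equation}
Let $\zeta$ be a primitive $N$th root of unity, let $\pi=\zeta-1$, and extend $\sigma$ by $\zeta\mapsto\zeta^{1+N/\ell}$.
Then $v(\sigma\pi-\pi)=1/(\ell-1)$, and $\sigma$ acts trivially on $\Z_\ell[\zeta]/(\sigma\pi-\pi)$.
The extension $\Q_\ell(\zeta)/L_\lambda$ is ramified, so $x\in\pi^2\Z_\ell[\zeta]$.
Hence $\sigma x-x$ is divisible by $\pi(\sigma\pi-\pi)$, which proves \eqref{E:close}.

Let $q_{\alpha,1},\dots,q_{\alpha,d_\alpha}$ be the coordinates of the points of $D$ in the disc of $\dia\alpha\infty$, with multiplicity, so $\sum_\alpha d_\alpha\le d$.
Put $\Psi_\alpha(z)=\prod_i(1-q_{\alpha,i}z)\in1+z\lambda[z]$.
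The corresponding polynomials for $\sigma D$ are the $\sigma\Psi_\alpha$.
In the disc of $\dia\alpha\infty$, the $1$-form attached to $f$ has the primitive $\sum_m a_1(\dia\alpha T_mf)q^m/m$.
Also, $\sum_i q_{\alpha,i}^m/m$ is the coefficient of $z^m$ in $-\log\Psi_\alpha$.
Therefore
\[
 Y=\sum_\alpha\sum_{m\ge1}\dia\alpha T_m\otimes b_{\alpha,m},
 \qquad\text{where}\qquad
 \sum_m b_{\alpha,m}z^m=-\log\Bigl(1+\frac{\sigma\Psi_\alpha-\Psi_\alpha}{\Psi_\alpha}\Bigr).
\]
Since $\sigma D\ne D$, there is a largest $j$ such that all the $\sigma\Psi_\alpha-\Psi_\alpha$ have coefficients in $\lambda^j$.
By \eqref{E:close}, the terms of degree at least $2$ in the series for the logarithm have coefficients in $\lambda^{j+1}$.
Thus $\sum_m b_{\alpha,m}z^m\equiv\Psi_\alpha-\sigma\Psi_\alpha\pmod{\lambda^{j+1}}$.
The right side has degree at most $d_\alpha$ and no constant term, and it is nonzero modulo $\lambda^{j+1}$ for some $\alpha$.
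\end{proof}

\begin{lemma}\label{L:rank}
If $X=X_0$, then at least $(\ell^n-\ell^{n-1})\lfloor p/(36\ell d)\rfloor$ pairs $(f,\chi)$ with $\chi$ faithful satisfy $L(f\otimes\chi,1)=0$.
\end{lemma}

\begin{proof}
Let $M=\lfloor p/(36\ell d)\rfloor$.
We first show that $T_1,\dots,T_{dM}$ are linearly independent in $\T/\ell\T$.
Otherwise the first $dM$ coefficients of the regular $1$-forms on $X_0$ over $\F_\ell$ satisfy a linear relation.
By Riemann--Roch, this curve then has a nonconstant function of degree at most $dM$, so
\[
 \#X_0(\F_{\ell^2})\le dM(\ell^2+1)\le(\ell-1)p/12.
\]
This contradicts Ogg's bound $\#X_0(\F_{\ell^2})\ge(\ell-1)(p+1)/12$ \cite{Ogg}.
Now $T_mT_i$ is $T_{mi}$ plus a combination of operators of smaller index.
Hence $T_1u,\dots,T_Mu$ are linearly independent in $\T/\ell\T$.

The ring $\Z_\ell[G]$ acts on the elements $T_mY$ through the discrete valuation ring $\Z_\ell[G]/(1+\sigma+\dots+\sigma^{\ell-1})\simeq\Z_\ell[\mu_{\ell^n}]$, whose residue map is the augmentation modulo $\ell$.
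If $T_1Y,\dots,T_MY$ were dependent over its fraction field, there would be a relation with integral coefficients, one of them a unit.
Reducing it modulo $\T\otimes\lambda^{j+1}$ would give a relation among the $T_mu$.
So $\dim_\Q Ay\ge(\ell^n-\ell^{n-1})M$.
Apply Lemma~\ref{L:kato} to the support of $y$.
\end{proof}

\begin{lemma}\label{L:relation}
If $X=X_1$, then the expression $u$ of Lemma~\ref{L:leading} satisfies
\[
 T_\ell^{k-2}(T_\ell-1)(T_\ell-\dia\ell)\,u\,\{\infty,0\}=0
 \qquad\text{in }H_1(X_1(\C),\mathrm{cusps};\F_\ell).
\]
\end{lemma}

\begin{proof}
Let $H=H_1(X_1(\C),\Z)$.
The cusps $a/N$ with $\ell\nmid a$ all have the same image in $X_1$.
So we may form the following variant of the element of Mazur and Tate \cite{MT}:
\[
 \theta=\sum_{a\in(\Z/N\Z)^\times}\{1/N,a/N\}\otimes\sigma_a^{-\kappa}\in H\otimes\Z[G].
\]
For faithful $\chi$, we have $\chi(\theta)=\sum_a\bar\chi^\kappa(a)\{\infty,a/N\}$.
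This lies in the part of $H\otimes\C$ fixed by $z\mapsto-\bar z$, which integration identifies with the dual of the space of cusp forms.
By \eqref{E:birch}, the $(f,\chi)$-component of $\theta$ therefore vanishes when $L(f\otimes\chi^\kappa,1)=0$.
By Lemma~\ref{L:kato}, the supports of $\theta$ and $y$ are disjoint.

The rule $(h\otimes\rho)*(t\otimes x)=th\otimes\rho x$ defines an $A$-bilinear map from $(H\otimes\Q[G])\times(\T\otimes L_\lambda)$ to $H\otimes L_\lambda$.
Disjointness of the supports gives $\theta*Y=0$.
Reducing modulo $H\otimes\lambda^{j+1}$ gives $u\theta_0=0$ in $H/\ell H$, where $\theta_0=\sum_a\{1/N,a/N\}$.

Put $S_i=\sum_{b\bmod\ell^i}\{\infty,b/\ell^i\}$.
The number of terms in $\theta_0$ is divisible by $\ell$, so $\theta_0\equiv S_k-S_{k-1}\pmod\ell$.
From the definition of $T_\ell$, we have $T_\ell S_0=S_1+\dia\ell S_0$ and $T_\ell S_i=S_{i+1}+\ell\dia\ell S_{i-1}$ for $i\ge1$.
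Hence $S_i\equiv T_\ell^{i-1}(T_\ell-\dia\ell)\{\infty,0\}\pmod\ell$ for $i\ge1$.
Since $k\ge2$, the lemma follows.
\end{proof}

\section{Proof of main theorem assuming two propositions}

The following two statements contradict the conclusions of Lemmas~\ref{L:relation} and~\ref{L:rank} in complementary ranges of $n$.
They are proved in Sections~\ref{S:intersection} and~\ref{S:nonvanishing}.

\begin{proposition}\label{P:independent}
Let $B\ge2$, and let $p$ be large in terms of $\ell$ and $B$.
Let $m_0$ be the least power of $\ell$ exceeding $p^{3/2}$.
Then any set of at most $B$ pairs $(i,\alpha)$, with $1\le i\le B$ and $\alpha\in\F_p^\times/\{\pm1\}$, gives linearly independent elements $\dia\alpha T_{m_0i}\{\infty,0\}$ of $H_1(X_1(\C),\mathrm{cusps};\F_\ell)$.
\end{proposition}

\begin{proposition}\label{P:nonvanishing}
Suppose that $N=N_n>p^{3/2}$.
The number of pairs $(f,\chi)$, with $f$ a newform of weight $2$ on $\Gamma_0(p)$ and $\chi$ a faithful character of $G_n$, such that $L(f\otimes\chi,1)=0$ is $O_\ell\bigl(pN^{1-1/(10\ell)}\bigr)$.
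\end{proposition}

We now prove Theorem~\ref{T:main}.
In Steps~\ref{Step:high}--\ref{Step:Merel}, suppose that $E(F)$ has a point of prime order $p$, with $p$ large in terms of $\ell$ and $d$.
Let $P\in X_1(F)$ be as in Lemma~\ref{L:cusp}, and let $D$ be the sum of its conjugates over $\Q_\infty$, so $\deg D\le d$.

\begin{enumerate}
\item\label{Step:high}
(Descend through the high layers on $X_0$.)
Let $D_0$ be the pushforward of $D$ to $X_0$, and let $L_n$ be the lowest layer over which $D_0$ is defined.
If $n\ge1$ and $N_n>p^{3/2}$, then Lemma~\ref{L:rank} and Proposition~\ref{P:nonvanishing} give
\[
 \lfloor p/(36\ell d)\rfloor=O_\ell\bigl(p^{1-3/(20\ell)}\bigr),
\]
which is false for large $p$.
So $n=0$ or $N_n\le p^{3/2}$.

\item\label{Step:lift}
(Return to $X_1$.)
We claim that $P$ has at most $d^2$ conjugates over $L_n$.
Since $\Q_\infty/L_n$ is totally ramified at $\ell$, each conjugate has the form $\iota P'$, with $P'$ a point of $D$ and $\iota$ in the inertia subgroup of $\Gal(\Qbar/L_n)$ at our fixed place.
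The point $\iota P'$ lies in the same residue disc as $P'$, and its image in $X_0$ is a point of $D_0$.
The map $X_1\to X_0$ is injective on that disc, so the claim follows.

\item\label{Step:low}
(Descend through the low layers on $X_1$.)
Let $D_1$ be the sum of the conjugates of $P$ over $L_n$, and let $L_{n'}$ be the lowest layer over which $D_1$ is defined.
Suppose that $n'\ge1$.
Then $N_{n'}\le N_n<m_0$.
Apply Lemma~\ref{L:relation} to $D_1$, with $d^2$ in place of $d$, and multiply the resulting relation by a suitable power of $T_\ell$.
Since $T_\ell T_m\equiv T_{\ell m}\pmod\ell$, we obtain
\[
 \sum_{\alpha,i}c_{\alpha,i}\dia\alpha\Bigl(T_{m_0\ell^2i}-(1+\dia\ell)T_{m_0\ell i}+\dia\ell T_{m_0i}\Bigr)\{\infty,0\}=0.
\]
There are at most $4d^2$ terms, and those of largest index do not cancel.
This contradicts Proposition~\ref{P:independent} with $B=4\ell^2d^2$.
So $D_1$ is defined over $\Q$.

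\item\label{Step:Merel}
(Bound the primes.)
Now $P$ has degree at most $d^2$ over $\Q$, so some elliptic curve over a number field of degree at most $d^2$ has a point of order $p$.
By Merel's theorem \cite{Mer}, $p$ is bounded effectively in terms of $d$.
This proves~(a).

\item\label{Step:powers}
(Bound the powers of each prime.)
We adapt the argument of \cite{KM,Fre}.
Let $p$ be any prime, possibly $\ell$.
By \cite{Abr}, we may choose $r\ge3$ such that $X_1(p^r)$ has gonality greater than $2d$ over $\C$.
The group $J_1(p^r)(\Q(\mu_{\ell^\infty}))$ is finitely generated \cite[Theorem~14.4]{Kat}, so $J_1(p^r)(\Q_\infty)=J_1(p^r)(L_n)$ for some $n$.
An effective divisor of degree at most $d$ over $\Q_\infty$ is therefore linearly equivalent to its conjugates over $L_n$, and by the gonality bound it equals them.
So every point of $X_1(p^r)$ of degree at most $d$ over $\Q_\infty$ has degree at most $d$ over $L_n$.
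By Frey's corollary of Faltings's theorem \cite{Fre}, a curve over a number field with a rational point and gonality greater than $2d$ has only finitely many points of degree at most $d$.

The noncuspidal ones among these points give finitely many elliptic curves $E_i$ over finite extensions $F_i$ of $\Q_\infty$.
If $E(F)$ has a point of order $p^j$ with $j\ge r$, then for some $i$ we have $F\supset F_i$ and $E\simeq E_i$ over $F$.
Thus $E_i$ has a point of order $p^j$ and degree at most $d$ over $F_i$.
If this happened for unbounded $j$, then by compactness the $p$-adic Tate module of some $E_i$ would have a nonzero element with finite orbit under $\Gal(\Qbar/F_i)$.
But an elliptic curve over a number field $K$ has finite torsion over $K(\mu_\infty)$ \cite{Rib}.
So $j$ is bounded in terms of $\ell$, $d$ and $p$.

Together with (a), this bounds the exponent of $E(F)_\tors$, and hence its order.
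This proves~(b).
\end{enumerate}

\section{Intersection analysis}\label{S:intersection}

Here we prove Proposition~\ref{P:independent}.
As in \cite{Mer,Par}, we look for a loop with nonzero intersection number.
In our range the geodesics involved wrap around $X_1(\C)$ and overlap, so the loop is found by counting.
Implied constants depend only on $\ell$, $B$ and $\varepsilon>0$.

Consider a combination $\sum_j c_j\dia{\alpha_j}T_{m_j}\{\infty,0\}$ of the given elements, with at least one term and with every $c_j\in\F_\ell^\times$.
Choose representatives $\alpha_j\in\F_p^\times$.
Number the terms so that $m=m_1$ is the largest of the $m_j$; then $m\asymp p^{3/2}$.
A \defi{crossing over $(a,b)\in\F_p^2$} is a triple $(j,x,y)$ with $x,y\in\Z^2$ and
\[
 x_1y_1>0,\qquad x_2y_2>0,\qquad x_1y_1+x_2y_2=m_j,\qquad \alpha_jx\equiv(a,b)\pmod p.
\]
(The same conditions govern the products of Eisenstein series in \cite{BG}.)
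Call $a\in\F_p^\times$ \defi{admissible} if it is not of the form $\pm\alpha_j\delta$ with $\delta\mid m_j$.
All but $O(\log p)$ residues are admissible.
Let $[a]$ be the cusp of $X_1$ represented by the reduced fractions with denominator congruent to $\pm a$.

\begin{lemma}\label{L:crossing}
The class $\dia{\alpha_j}T_{m_j}\{\infty,0\}$ is represented by a sum $Z_j$ of geodesics with the following property.
For admissible $a$ and $b$, the chain $Z_j$ avoids $[a]$ and $[b]$, and there is a path $\Lambda_{a,b}$ from $[a]$ to $[b]$, independent of $j$, whose intersections with $Z_j$ are transverse and correspond bijectively to the crossings $(j,x,y)$ over $(a,b)$.
\end{lemma}

\begin{proof}
Let $I$ be the imaginary axis, oriented from $\infty$ to $0$.
Let $\Delta_j$ be the set of integer matrices of determinant $m_j$ with bottom row congruent to $(0,\alpha_jm_j)$ modulo $p$.
Take $Z_j$ to be the sum of the images of $MI$ for $M\in\Gamma_1(p)\backslash\Delta_j$.
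Choose $g\in\operatorname{SL}_2(\Z)$ with bottom row congruent to $(a,b)$, and let $\Lambda_{a,b}$ be the image of $gI$.

Since $\Gamma_1(p)$ acts freely on the upper half plane, we must find the $M\in\Delta_j$ for which $g^{-1}MI$ meets $I$.
Write
\[
 g^{-1}M=\begin{pmatrix}x_2&y_1\\-x_1&y_2\end{pmatrix}.
\]
The condition $M\in\Delta_j$ says that $x\cdot y=m_j$ and $\alpha_jx\equiv(a,b)$.
The endpoints of $g^{-1}MI$ are $-x_2/x_1$ and $y_1/y_2$.
We have $x_1x_2\ne0$ because $ab\ne0$.
We have $y_1y_2\ne0$ because otherwise $x_1$ or $x_2$ would divide $m_j$, contrary to admissibility.
So no $g^{-1}MI$ shares an endpoint with $I$, which shows that $Z_j$ avoids $[a]$ and $[b]$.
Finally, $g^{-1}MI$ crosses $I$ if and only if its endpoints have opposite signs.
This means that $x_1y_1$ and $x_2y_2$ have the same sign, which must be positive.
\end{proof}

\begin{lemma}\label{L:isolated}
There are $\gg p$ pairs $(a,b)$, with distinct first coordinates and distinct second coordinates, over each of which there is exactly one crossing.
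\end{lemma}

\begin{proof}
Let $h_1=\lceil(Bm/p)^{1/2}\rceil$ and $h_2=h_1+1$, so $h=(h_1,h_2)$ is primitive and $h_1,h_2\asymp p^{1/4}$.
Put $K=m/(h_1h_2)$; then $p\ll K\le p/B$.
The solutions $v\in\Z_{>0}^2$ of $v\cdot h=m$ form a progression with difference $(h_2,-h_1)$ and with $K+O(1)$ terms.
In particular, either coordinate of $v$ modulo $p$ determines $v$.
A common prime factor of $v_1$ and $v_2$ divides $m$, so it is at most $\max(\ell,B)$, and each such prime rules out at most one residue class of terms.
Hence the set $V$ of primitive solutions has $\gg p$ elements.

For $v\in V$, the triple $(1,v,h)$ is a crossing over $\alpha_1v$.
We show that for all but $o(p)$ elements $v\in V$ there is no other crossing $(j,x,y)$ over $\alpha_1v$.

\emph{Case 1: $y=rh$ for some integer $r$.}
Then $x\cdot h=m_j/r$, and $x_1,x_2$ have the sign of $r$.
Write $m_j/(rm)=\mu/\nu$ in lowest terms with $\nu>0$.
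Then $\mu$ divides $m_j/m_0$, so $|\mu|\le B$.
Taking the scalar product of $\alpha_jx\equiv\alpha_1v$ with $h$ gives $\alpha_j\mu\equiv\alpha_1\nu$, so $\nu x\equiv\mu v\pmod p$.
Since $\nu x-\mu v$ is orthogonal to $h$, it equals $t(h_2,-h_1)$ with $p\mid t$.
The numbers $\nu x_1$ and $\mu v_1$ have the same sign, and both are less than $|\mu|m/h_1$ in absolute value.
So $|t|<|\mu|K\le p$, and $t=0$.
As $v$ is primitive, $\nu=1$.
Since $m_j\le m$, this forces $m_j=m$ and $\mu=r=\pm1$.
Then $\alpha_j=\pm\alpha_1$, so $j=1$, $\mu=1$, and $(j,x,y)=(1,v,h)$.

\emph{Case 2: $y$ is not proportional to $h$.}
Fix $j$, and suppose that $|x_2|\ge|x_1|$; the other case is symmetric.
Since $x_2$ determines $v$, the crossings with $|x_2|\le p^{9/10}$ affect only $O(p^{9/10})$ elements of $V$.
For the remaining crossings, $|y_2|\le m/|x_2|<mp^{-9/10}$.
The integer $w=x\cdot h$ satisfies
\[
 \alpha_jw\equiv\alpha_1m\pmod p,\qquad |w|\le2h_2|x_2|\le2h_2m/|y_2|.
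\]
These conditions do not involve $v$.
So the total number of possible pairs $(y_2,w)$ is
\[
 \ll\sum_{1\le t\le mp^{-9/10}}\Bigl(1+\frac{h_2m}{pt}\Bigr)\ll p^{3/4}\log p.
\]
Moreover,
\[
 wy_2-m_jh_2=x_1(h_1y_2-h_2y_1)\ne0.
\]
By the divisor bound, each pair $(y_2,w)$ allows $O(p^\varepsilon)$ values of $x_1$.
Then $w$ and $x_1$ determine $x_2$, and hence $v$.
So these crossings affect $O(p^{3/4+\varepsilon})$ elements of $V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:independent}]
Let $\Sigma\subset\F_p^2$ be the set of pairs over which there is a crossing.
It is symmetric, and $\#\Sigma\ll m^{1+\varepsilon}$ by the divisor bound.
Call $a\in\F_p$ \defi{heavy} if $(a,c)\in\Sigma$ for more than $p/3$ values of $c$.
There are $O(p^{1/2+\varepsilon})$ heavy residues.
So we can choose $(a,b)$ as in Lemma~\ref{L:isolated} with $a$ and $b$ admissible and not heavy.
We can then choose an admissible $c$ with $(b,c)\notin\Sigma$ and $(c,a)\notin\Sigma$.

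By Lemma~\ref{L:crossing}, the loop $\Lambda_{a,b}+\Lambda_{b,c}+\Lambda_{c,a}$ avoids the set $S$ of endpoints of the $Z_j$, and it meets $\sum_jc_jZ_j$ exactly once, transversally.
The intersection number is therefore nonzero in $\F_\ell$.
So $\sum_jc_jZ_j$ is nonzero in $H_1(X_1(\C),S;\F_\ell)$, and this group injects into $H_1(X_1(\C),\mathrm{cusps};\F_\ell)$.
\end{proof}

\section{Nonvanishing analysis}\label{S:nonvanishing}

Here we prove Proposition~\ref{P:nonvanishing}.
Implied constants depend only on $\ell$ and $\varepsilon>0$, and we may assume that $N$ is large.
Let $s$ be the largest power of $\ell$ with $s\le N^{1/4}$.
Write $e(x)=e^{2\pi ix}$.
We use the Ramanujan bound $a_m(f)\ll m^{1/2+\varepsilon}$ throughout.

Let $\Xi$ be the image in $(\Z/s\Z)^\times$ of the roots of unity in $\Z_\ell$; it has order at most $\ell$.
For $\phi\colon(\Z/N\Z)^\times\to\C$ and $\xi\in\Xi$, put
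\[
 \|\phi\|^2=\frac1N\sum_a|\phi(a)|^2,\qquad
 (\Pi_\xi\phi)(a)=\frac1s\sum_{h\bmod s}e(-\xi h/s)\,\phi(a+hN/s).
\]
The operator $\Pi_\xi$ fixes the function $e(ma/N)$ if $m\equiv\xi\pmod s$, and kills it otherwise.
For a newform $f$, put
\[
 \phi_f(a)=2\pi i\int_{i\infty}^{a/N}f(z)\,dz-e(a/N).
\]

\begin{lemma}\label{L:galois}
For each $f$, the number of faithful $\chi$ with $L(f\otimes\chi,1)=0$ is at most $\ell N\sum_{\xi\in\Xi}\|\Pi_\xi\phi_f\|^2$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the group of characters of $G_n$ of conductor dividing $s$; these are the characters of $(\Z/s\Z)^\times/\Xi$.
The automorphisms of $\C$ fixing the coefficients of $f$ act on the values of a faithful $\chi$ through a subgroup of $(\Z/\ell^n\Z)^\times$.
Its index $g$ is at most the genus of $X_0$, so $g<p<N^{2/3}$.
The subgroup contains all $g$th powers, and hence all residues congruent to $1$ modulo $2\ell g$.
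The character $\chi^{2\ell g}$ has order at least $\ell^n/(2\ell g)\gg N^{1/3}$, so its powers include $\mathcal H$.
Thus every $(f,\chi\eta)$ with $\eta\in\mathcal H$ is Galois conjugate to $(f,\chi)$.
By \cite{Shi}, if $L(f\otimes\chi,1)=0$, then $L(f\otimes\chi\eta,1)=0$ for all $\eta\in\mathcal H$.

Put $\calL\phi(\chi)=\tau(\bar\chi)^{-1}\sum_a\bar\chi(a)\phi(a)$.
This transform sends $e(ma/N)$ to $\chi(m)$.
Since these functions span, we have
\[
 \frac1{\#\mathcal H}\sum_{\eta\in\mathcal H}\calL\phi(\chi\eta)=\sum_{\xi\in\Xi}\calL\Pi_\xi\phi(\chi)
\]
for every $\phi$.
By \eqref{E:birch}, $\calL\phi_f(\chi)=L(f\otimes\chi,1)-1$.
So for $\phi=\phi_f$ and each $\chi$ being counted, both sides equal $-1$, and hence $\ell\sum_\xi|\calL\Pi_\xi\phi_f(\chi)|^2\ge1$.
Sum over $\chi$, using the inequality $\sum_\chi|\calL\phi(\chi)|^2\le N\|\phi\|^2$ given by orthogonality of characters.
\end{proof}

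We also need a lattice point count, of the kind used in \cite{SX}.
For $R\ge s$, let $\calB$ be the box defined by $|\re z|\le1/(4R)$ and $1/(4R)\le\im z\le2/R$.
For real $x$ and $x'$, let $\nu(x,x')$ be the number of $\gamma\in\Gamma_0(p)/\{\pm1\}$ such that $\gamma(x+\calB)$ meets $x'+\calB$.
It depends only on $x$ and $x'$ modulo $1$.

\begin{lemma}\label{L:count}
We have
\[
 \sum_{a\bmod N}\ \sum_{h\bmod s}\nu\Bigl(\frac aN,\frac aN+\frac hs\Bigr)\ll N+\frac{s(R+N)R^\varepsilon}{p}.
\]
\end{lemma}

\begin{proof}
We count triples $(a,h,\gamma)$ with $0\le a<N$, $0\le h<s$ and $\gamma=\left(\begin{smallmatrix}\alpha&\beta\\c&\delta\end{smallmatrix}\right)$, where $c\ge0$.
If $c=0$, then $h=0$ and $\gamma=1$, which gives $N$ triples.

Let $c>0$.
Take $z\in a/N+\calB$ with $\gamma z\in a/N+h/s+\calB$, and put $w=cz+\delta$ and $t=\alpha+\delta$.
Comparing $\im\gamma z$ with $\im z$ gives $|w|\asymp1$.
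So $c\ll R$ and $\delta\ll c$.
Also,
\begin{equation}\label{E:trace}
 t-w-w^{-1}=c(\gamma z-z)=ch/s+O(c/R).
\end{equation}
Given $c$ and $h$, this leaves $O(1)$ values of $t$.
Next, $\delta^2-t\delta+1\equiv0\pmod c$.
A residue modulo a prime power $r^i$ has at most $4r^{\lfloor i/2\rfloor}$ square roots.
So there are $O(c^\varepsilon c_0)$ choices for $\delta$, where $c_0^2$ is the largest square dividing $c$.
These data determine $\gamma$.

Given $\gamma$ and $h$, equation \eqref{E:trace} puts $w$ within $O(\sqrt{c/R})$ of a root of a fixed monic quadratic polynomial.
So $a/N$ lies in one of two intervals of length $O(1/\sqrt{cR})$.
The number of triples with $c>0$ is therefore
\[
 \ll sR^\varepsilon\sum_{c\ll R,\ p\mid c}c_0\Bigl(1+\frac N{\sqrt{cR}}\Bigr).
\]
To finish, sum over dyadic ranges of $c$, using
\[
 \sum_{c\le C,\ p\mid c}c_0\le\sum_{r\le\sqrt C}\frac{rC}{\operatorname{lcm}(p,r^2)}\ll\frac Cp\log2C.\qedhere
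\]
\end{proof}

\begin{lemma}\label{L:variance}
For each $\xi\in\Xi$, we have $\sum_f\|\Pi_\xi\phi_f\|^2\ll pN^\varepsilon s^{-1/(2\ell)}$.
\end{lemma}

\begin{proof}
For $R\ge1$, put
\[
 U_R(x)=2\pi i\int_{i\infty}^{x+i/R}f(z)\,dz=\sum_{m\ge1}\frac{a_m(f)}m\,e^{-2\pi m/R}\,e(mx).
\]
If $b_m$ denotes the coefficient of $e(mx)$, then comparison with an integral gives, for $1\le r\le Q$,
\begin{equation}\label{E:progression}
 \sum_{m\equiv r\ (\mathrm{mod}\ Q)}|b_m|\le|b_r|+O(R^{1/2+\varepsilon}/Q).
\end{equation}

For a unit $a$, define $a'$ by $paa'\equiv-1\pmod N$.
The matrix
\[
 \begin{pmatrix}pa'&-(1+paa')/N\\pN&-pa\end{pmatrix}
\]
represents the Atkin--Lehner involution, so it preserves $f(z)\,dz$ up to sign.
It sends $a/N+iy$ to $a'/N+i/(pN^2y)$.
Set
\[
 R_1=Ns^{3/4},\qquad R_3=pN^2/R_1=pNs^{-3/4},\qquad R_2=\min(R_3,Ns^{-1/4}).
\]
Cutting the path of integration at height $1/R_1$ gives $\phi_f=\phi_1\pm(\phi_2+\phi_3)$, where
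\begin{align*}
 \phi_1(a)&=U_{R_1}(a/N)-e(a/N),\\
 \phi_2(a)&=U_{R_2}(a'/N),\\
 \phi_3(a)&=U_{R_3}(a'/N)-U_{R_2}(a'/N).
\end{align*}
Since $s^2\mid N$, we also have
\begin{equation}\label{E:inverse}
 (a+hN/s)'\equiv a'+p{a'}^2hN/s\pmod N.
\end{equation}
There are fewer than $p$ newforms.
We bound the first two pieces for each $f$ separately, and the third on average.

\emph{The first piece.}
Let $b_m$ be the coefficients of $U_{R_1}$, with $b_1$ replaced by $b_1-1=O(1/R_1)$.
If $r>1$ and $r\equiv\xi\pmod s$, then $r^{\#\Xi}\equiv1\pmod s$, so $r>s^{1/\ell}$.
By Parseval's identity and \eqref{E:progression},
\[
 \|\Pi_\xi\phi_1\|^2\ll\sum_{\substack{1\le r\le N\\r\equiv\xi\ (\mathrm{mod}\ s)}}\Bigl(|b_r|^2+\frac{R_1N^\varepsilon}{N^2}\Bigr)\ll N^\varepsilon\bigl(s^{-1/\ell}+s^{-1/4}\bigr).
\]

\emph{The second piece.}
Let $b_m$ be the coefficients of $U_{R_2}$.
By \eqref{E:inverse}, $\Pi_\xi\phi_2(a)$ is the sum of $b_me(ma'/N)$ over those $m$ with $mp{a'}^2\equiv\xi\pmod s$.
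Fix $a'$ modulo $s$, and apply Parseval's identity modulo $N/s$.
A given class of $m$ modulo $s$ occurs for at most four classes of $a'$.
So \eqref{E:progression} gives
\[
 \|\Pi_\xi\phi_2\|^2\le\frac4s\sum_{r=1}^{N/s}\Bigl(\sum_{m\equiv r\ (\mathrm{mod}\ N/s)}|b_m|\Bigr)^2\ll N^\varepsilon\Bigl(\frac1s+\frac{R_2}N\Bigr)\ll N^\varepsilon s^{-1/4}.
\]

\emph{The third piece.}
This is zero unless $R_3>R_2=Ns^{-1/4}$, in which case $p>s^{1/2}$.
It is then a sum of $O(\log N)$ functions
\[
 \psi_f(a)=U_{R'}(a'/N)-U_R(a'/N),\qquad R_2\le R\le R'\le\min(2R,R_3).
\]
Apply the mean value property on discs of radius $1/(4R)$.
This gives a function $k\ll R$, supported on $\calB$ and independent of $f$, such that
\[
 U_{R'}(x)-U_R(x)=\int f(z)\,k(z-x)\,d\mu(z),
\]
where $\mu$ is Euclidean area.
By \eqref{E:inverse}, we have $\Pi_\xi\psi_f(a)=\int fK_a\,d\mu$, where
\[
 K_a(z)=\frac1s\sum_{h\bmod s}\omega_{a,h}\,k(z-a'/N-h/s),\qquad|\omega_{a,h}|=1.
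\]
Let $\dia{f,g}=\int_{X_0(\C)}f\bar g\,d\mu$ be the Petersson product.
Unfolding gives $\int fK_a\,d\mu=\dia{f,P_a}$, where $P_a(z)=\sum_\gamma\overline{K_a(\gamma z)}\,\gamma'(z)$ and $\gamma$ runs over $\Gamma_0(p)/\{\pm1\}$.
By Bessel's inequality and a second unfolding,
\begin{align*}
 \sum_f\frac{|\Pi_\xi\psi_f(a)|^2}{\dia{f,f}}
 \le\dia{P_a,P_a}
 &\le\sum_\gamma\int|K_a(z)\,K_a(\gamma z)\,\gamma'(z)|\,d\mu(z)\\
 &\ll\frac1{s^2}\sum_{h_1,h_2\bmod s}\nu\Bigl(\frac{a'}N+\frac{h_1}s,\frac{a'}N+\frac{h_2}s\Bigr).
\end{align*}
The last step uses the Cauchy--Schwarz inequality and $\int|k|^2\,d\mu\ll1$.
Now sum over $a$ and apply Lemma~\ref{L:count}, noting that $s\mid N$ and $R\ge s$:
\[
 \sum_f\frac{\|\Pi_\xi\psi_f\|^2}{\dia{f,f}}\ll N^\varepsilon\Bigl(\frac1s+\frac{R_3+N}{pN}\Bigr)\ll N^\varepsilon s^{-1/2}.
\]
The strip $\im z\ge\sqrt3/(2p)$ and its image under the Atkin--Lehner involution cover $Y_0(p)(\C)$.
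Integrating $|f|^2$ over one period of this strip gives $\dia{f,f}\ll p^{1+\varepsilon}$.
Hence $\sum_f\|\Pi_\xi\phi_3\|^2\ll pN^\varepsilon s^{-1/2}$.

Each of the exponents $1/\ell$, $1/4$ and $1/2$ is at least $1/(2\ell)$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:nonvanishing}]
By Lemmas~\ref{L:galois} and~\ref{L:variance}, the number of pairs is
\[
 \ll pN^{1+\varepsilon}s^{-1/(2\ell)}\ll pN^{1+\varepsilon-1/(8\ell)}.
\]
Take $\varepsilon=1/(40\ell)$.
\end{proof}

\end{document}
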